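\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lem}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Bem}[Theorem]{Remark}

\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}

\title{Unique continuation theorems for natural elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B60; 58J05; 58E20; 53C42}
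\keywords{unique continuation; natural operators; GJMS operators; polyharmonic submanifolds; Skyrme energy}

\begin{document}

\begin{abstract}
We prove that every natural elliptic operator on a smooth Riemannian manifold, of any order and on any tensor or spinor bundle, has the strong unique continuation property. In the self-adjoint case its eigensections obey the Donnelly--Fefferman bound. Strong unique continuation also holds for the nonlinear equations for maps and submanifolds that scale like a power of the Laplacian. Without the scaling condition it fails already in order two: distinct smooth critical points of the Skyrme energy can agree on an open set.
\end{abstract}

\maketitle

\section{Introduction and results}

Many of the distinguished objects of Riemannian geometry are solutions of elliptic systems. For a map \(\phi\colon(M,g)\to(N,h)\) the basic examples are the critical points of the energy \(\int_M|d\phi|^2\,dV\) and of the bienergy \(\int_M|\tau(\phi)|^2\,dV\), where \(\tau(\phi)=\tr_g\nabla d\phi\). These are the harmonic and the biharmonic maps. Although the metrics are only smooth, such maps are as rigid as analytic ones \cite{Sampson,BO}.

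\begin{Theorem}[Sampson; Branding--Oniciuc]
Two harmonic maps, or two biharmonic maps, which coincide on a non-empty open subset of a connected manifold coincide everywhere.
\end{Theorem}

Ellipticity alone does not explain this, because Pli\'s \cite{Plis} found elliptic equations with smooth coefficients for which unique continuation fails. It has long been expected that the equations of geometry, at least those of second order, are never of this kind, see Kazdan \cite{Kazdan} and the introduction of \cite{BO}. The expectation has been confirmed one equation at a time, usually by a reduction to Aronszajn's theorem \cite{Aronszajn}. This was done for polyharmonic maps in \cite{BMOR}; see also \cite{BLO} for biharmonic hypersurfaces.

We show that the expectation is correct, in every order, for equations that respect the scaling of the metric, and that it is false in general.

Let \(m=\dim M\geq2\) and let \(G\) be \(O(m)\), \(SO(m)\) or \(\operatorname{Spin}(m)\). We also allow an auxiliary principal bundle with a connection and a compact structure group \(G'\). A \emph{geometric bundle} is a vector bundle associated with an orthogonal representation of \(G\times G'\), such as a twisted tensor or spinor bundle. An operator \(P\) between geometric bundles is \emph{natural of weight \(d\geq1\)} if \(Pu\) is a finite sum of terms
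\begin{equation}\label{natural}
L\left(\nabla^{i_1}R\otimes\dots\otimes\nabla^{i_p}R\otimes\nabla^ju\right),\qquad (i_1+2)+\dots+(i_p+2)+j\leq d.
\end{equation}
Here \(p\geq0\), each \(R\) is the Riemannian or the auxiliary curvature, and \(L\) is induced by an equivariant linear map. With equality in \eqref{natural} these are the classical homogeneous natural operators, compare \cite{Stredder}. We call \(P\) \emph{elliptic} if its symbol of order \(d\) is injective at every real covector \(\xi\neq0\). The symbol need not be scalar, and \(P\) may be overdetermined.

\begin{Theorem}\label{thm-linear}
Let \(P\) be a natural elliptic operator and let \(Pu=0\). If \(u\) vanishes to infinite order at one point, then \(u=0\). Consequently, the zero set of a non-trivial solution lies in a countable union of hypersurfaces.
\end{Theorem}

For eigensections we obtain the bound proved by Donnelly and Fefferman \cite{DF} for the Laplacian. Spherical harmonics show that its exponent is optimal.

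\begin{Theorem}\label{thm-eigen}
Let \(P\) be a formally self-adjoint natural elliptic operator of weight \(d\) on a closed manifold. There are \(C,r_1>0\) such that every solution of \(Pu=\lambda u\) satisfies
\[
\|u\|_{L^2(B_r(x))}\geq r^{C(1+|\lambda|^{1/d})}\|u\|_{L^2(M)},\qquad x\in M,\quad 0<r<r_1.
\]
In particular, if \(u\neq0\), it vanishes to order at most \(C(1+|\lambda|^{1/d})\) at every point.
\end{Theorem}

The nonlinear theorem uses only one feature of \eqref{natural}. The Lie algebra \(\mathfrak{so}(T_xM)\) acts on the fibres of a geometric bundle. We say that a vector has \emph{spin at most \(s\)} if it lies in an invariant subspace on which the rotation \(e_1\wedge e_2\), with \(e_1,e_2\) orthonormal, has only eigenvalues of modulus at most \(s\). For instance, a tensor with \(s\) indices in \(TM\) has spin at most \(s\). An operator between geometric bundles \(E\) and \(F\) is \emph{admissible of weight \(d\)} if it can be written as
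\begin{equation}\label{admissible}
P=\sum_{q=0}^dT_q\nabla^{d-q},\qquad T_q\in\Gamma\left(\Hom\left((T^*M)^{\otimes(d-q)}\otimes E,F\right)\right)\ \text{ of spin at most }2q.
\end{equation}

\begin{Theorem}\label{thm-nonlinear}
Let \(\cE\) be a smooth nonlinear differential operator of order \(d\geq1\) between geometric bundles, and let \(\cE(u_1)=\cE(u_2)\). Assume that the linearization of \(\cE\) at \(u_1\) is elliptic and admissible of weight \(d\). If \(u_1\) and \(u_2\) agree to infinite order at one point, then \(u_1=u_2\).
\end{Theorem}

No condition is imposed on the nonlinear terms. We apply the theorem to two classes of equations. For maps \(\phi\colon M\to N\) consider
\begin{equation}\label{eq-maps}
\Delta^{k-1}\tau(\phi)+\mathcal R(\phi)=0.
\end{equation}
Here \(\mathcal R(\phi)\) is a linear combination of contractions, of total weight at most \(2k\), of the tensors \(\nabla^id\phi\) with \(i\leq2k-2\) (weight \(i+1\)), of the tensors \(\nabla^iR^M\) (weight \(i+2\)), and of fixed tensor fields on \(N\) (weight \(0\)). For submanifolds of \(N\), with second fundamental form \(A\) and mean curvature vector \(H\), consider
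\begin{equation}\label{eq-sub}
(\Delta^\perp)^{k-1}H+\mathcal R=0.
\end{equation}
Here the normal field \(\mathcal R\) is a linear combination of contractions, of total weight at most \(2k-1\), of the tensors \(\nabla^iA\) with \(i\leq2k-3\) (weight \(i+1\)) and of tangential and normal components of \(\nabla^iR^N\) (weight \(i+2\)). Biharmonic and polyharmonic submanifolds and Willmore surfaces satisfy equations of this form. In \eqref{eq-sub} the metric of the domain depends on the solution.

\begin{Theorem}\label{thm-geometric}
Two solutions of \eqref{eq-maps} which agree to infinite order at a point are identical. Two submanifolds which solve \eqref{eq-sub} and have contact of infinite order at a point coincide near that point.
\end{Theorem}

The Skyrme energy \cite{Manton}
\[
\int_M\left(|d\phi|^2+|\Lambda^2d\phi|^2\right)dV
\]
has an Euler--Lagrange system of second order which is strongly elliptic along every map. This system contains terms of weight four, so it violates the weight condition in \eqref{eq-maps}. Our last result shows that Sampson's theorem fails for it.

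\begin{Theorem}\label{thm-skyrme}
There are connected Riemannian manifolds \(M,N\) and two distinct smooth critical points \(\phi_1,\phi_2\colon M\to N\) of the Skyrme energy which agree on a non-empty open set.
\end{Theorem}

\begin{Bem}
\begin{enumerate}
\item The closest general results concern \(\Delta^k\) perturbed by terms of order at most \(3k/2\). They go back to Protter \cite{Protter}; see \cite{Lin,CK} for strong unique continuation. A natural operator with leading term \(\Delta^k\) usually contains terms of order \(2k-2\), which are outside this range for \(k\geq5\). Systems with a non-scalar symbol have been treated individually, as in \cite{AM} for the Lam\'e system.
\item Theorems \ref{thm-linear} and \ref{thm-eigen} apply to the GJMS operators \cite{GJMS} of all orders, to the Rarita--Schwinger and higher spin Dirac operators, and to the elliptic Stein--Weiss operators \cite{Branson}. To our knowledge they are new for general order and general spin. For the role of unique continuation in the spectral theory of GJMS operators, see \cite{HPP}.
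\item We do not treat equations of Yang--Mills type, which are elliptic only modulo gauge, or degenerate equations such as the \(p\)-Laplace equation \cite{Alessandrini}. The manifolds in Theorem \ref{thm-skyrme} are non-compact and of large dimension, and we make no claim about the three-dimensional Skyrme model.
\end{enumerate}
\end{Bem}

All objects are smooth and all manifolds are connected. We write \(\Delta=\tr_g\nabla^2\), and the symbol of \(T\nabla^j\) is \(T(\xi^{\otimes j}\otimes\,\cdot\,)\). Constants denoted by \(C\) may change from line to line.

\section{Proofs of the theorems}

We differentiate the equation many times, until it expresses a high power of \(\Delta\) through terms whose order is smaller by a large amount. The bound on the spin then forces most of the derivatives in these terms to combine into Laplacians, and the nonlinear terms become harmless. The resulting inequality is within reach of an iterated Carleman estimate of second order, as in \cite{Protter}.

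\subsection{Admissible operators}

We use the following elementary properties of the spin.
\begin{enumerate}
\item[(S1)] It is subadditive under tensor products, and equivariant linear maps do not increase it.
\item[(S2)] The vectors of spin at most \(s\) form a parallel subbundle. Hence \(\nabla\) increases the spin by at most one.
\item[(S3)] The space \(\mathcal H^a\) of harmonic polynomials of degree \(a\) is irreducible and contains \(\Re(\xi_1+i\xi_2)^a\). Hence none of its non-zero elements has spin less than \(a\).
\end{enumerate}
A vector of spin zero is invariant, since the conjugates of \(e_1\wedge e_2\) span \(\mathfrak{so}(m)\). The tensor \(\nabla^iR\) has spin at most \(i+4\leq2(i+2)\), so natural operators are admissible by (S1).

\begin{Lem}\label{lem-algebra}
The composition of admissible operators of weights \(d\) and \(d'\) is admissible of weight \(d+d'\). Every admissible operator has a representation \eqref{admissible} in which the covariant derivatives are symmetrized.
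\end{Lem}

\begin{proof}
By the Leibniz rule the composition is a sum of terms whose coefficient is a contraction of \(T_q\otimes\nabla^iT'_{q'}\) and whose order is \(d+d'-(q+q'+i)\). This coefficient has spin at most \(2q+2q'+i\). By the Ricci identity, \(\nabla^j\) differs from its symmetrization by a natural operator of weight \(j\) and order at most \(j-2\). The second claim follows by induction on the order.
\end{proof}

\begin{Lem}\label{lem-normal}
Assume that all vectors of \(E\) have spin at most \(s\), and let \(K\geq n\geq\max\{1,2s\}\) be integers. Let \(B\colon\Gamma(E)\to\Gamma(E)\) be admissible of weight \(2K\) and of order at most \(2K-n\). Then, with smooth coefficients \(C_{a,\ell}\),
\[
B=\sum_{\ell=n}^K\ \sum_{a\leq3\ell/2}C_{a,\ell}\nabla^a\Delta^{K-\ell}.
\]
\end{Lem}

\begin{proof}
Let \(2K-q\) be the order of \(B\), so that \(q\geq n\). By Lemma \ref{lem-algebra} the symbol of this order has spin at most \(2q\). Its decomposition into harmonic polynomials reads
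\[
\sum_{a+q=2\ell}C_{a,\ell}(\xi)\,|\xi|^{2(K-\ell)},\qquad C_{a,\ell}\in\Gamma(\mathcal H^a\otimes\End E),
\]
and each \(C_{a,\ell}\) has spin at most \(2q\) by (S1). Suppose that \(C_{a,\ell}\neq0\) at some point. Pairing it with a suitable element of \((\End E)^*\), we get a non-zero element of \(\mathcal H^a\) of spin at most \(2q+2s\). By (S3),
\[
a\leq2q+2s\leq3q=3(2\ell-a),\qquad\text{that is,}\qquad a\leq3\ell/2.
\]
The difference \(B-\sum C_{a,\ell}\nabla^a\Delta^{K-\ell}\) is admissible of weight \(2K\) and has smaller order, so we can repeat the argument.

It remains to rewrite the terms with \(\ell<n\). Such a term is \(\Delta^{K-n}\) followed by an operator of order \(a+2(n-\ell)=2n-q\leq n\). It is therefore a sum of permitted terms with \(\ell=n\).
\end{proof}

\begin{Lem}\label{lem-iterate}
Let \(P\) be elliptic and admissible of weight \(d\), and put \(k=d\cdot\operatorname{rank}E\). For every \(n\geq1\) there is an identity
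\[
\Delta^{kn}=Q_nP+B_n,
\]
where \(Q_n\) has order at most \(2kn-d\), and \(B_n\) is admissible of weight \(2kn\) and has order at most \(2kn-n\).
\end{Lem}

\begin{proof}
The symbol \(\sigma(\xi)\) of \(P\) has spin zero, so it is equivariant under rotations. Hence \(\det(\sigma^*\sigma)=c(x)|\xi|^{2k}\), and \(c>0\) by ellipticity. The polynomial \(c^{-1}\operatorname{adj}(\sigma^*\sigma)\sigma^*\) is equivariant of degree \(2k-d\). Substituting \(\nabla\) for \(\xi\) in it, we obtain an admissible operator \(Q_1\) such that \(B_1=\Delta^k-Q_1P\) has order at most \(2k-1\). Now set
\[
Q_{n+1}=\Delta^kQ_n+B_nQ_1,\qquad B_{n+1}=[\Delta^k,B_n]+B_nB_1.
\]
The identity follows by induction, and admissibility follows from Lemma \ref{lem-algebra}. As \(\Delta^k\) has a scalar symbol, the order of \(B_{n+1}\) exceeds that of \(B_n\) by at most \(2k-1\).
\end{proof}

\subsection{A Carleman estimate}

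Let \(r\) be the distance from \(x_0\in M\) and let \(D_r=B_r(x_0)\). For a large parameter \(\beta\), the weight \(\omega(r)=r^{-\beta}e^{\beta\sqrt r}\) is decreasing on \((0,1]\). For sections of \(E\otimes\C\) put
\[
\|u\|_{j,\nu}=\sum_{a\leq j}\left\|r^\nu\omega\,(r/\beta)^a\nabla^au\right\|_{L^2(r^{-m}dV)}.
\]
The next estimate is of a standard type \cite{Aronszajn,DF,Bakri}, see also \cite[Section 17.2]{Hormander}. We include the proof because we need a complex spectral parameter. All constants in this subsection are locally uniform in \(x_0\).

\begin{Lem}\label{lem-carleman}
Given \(j\geq0\), \(\nu\in\R\) and \(C_0>0\), there are \(r_0\in(0,1)\) and \(\beta_0,C>0\) such that
\[
\beta^{3/2}\|u\|_{j+2,\nu+1/4}\leq C\|(\Delta+z)u\|_{j,\nu+2}
\]
whenever \(\beta\geq\beta_0\), \(z\in\C\), \(|z|\leq C_0\beta^2\), and \(u\) has compact support in \(D_{r_0}\setminus\{x_0\}\).
\end{Lem}

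\begin{proof}
Use a smooth orthonormal frame of \(E\) and geodesic polar coordinates \((r,\theta)\), and put \(t=\log r\). Then \(r^2\Delta\) equals \(\partial_t^2+(m-2)\partial_t+L_t\), up to an operator of first order in \((\partial_t,\nabla_\theta)\) with coefficients \(O(e^t)\). Here \(L_t=\operatorname{div}(\gamma_t^{-1}\nabla_\theta)\), the divergence is that of the round sphere, and \(\gamma_t\) tends to the round metric as \(t\to-\infty\), with \(\partial_t\gamma_t=O(e^t)\).

Set \(v=r^\nu\omega u\) and \(\rho=\beta(1-\frac12e^{t/2})-\nu+\frac{m-2}2\). We may assume \(\beta/2\leq\rho\leq2\beta\). We have \(r^{\nu+2}\omega(\Delta+z)u=(S_++S_-+S_0)v\), where
\[
S_+=\partial_t^2+\rho^2-\tfrac{(m-2)^2}4+L_t+e^{2t}\Re z,\qquad S_-=2\rho\,\partial_t+\rho'+ie^{2t}\Im z,
\]
and \(|S_0v|\leq Ce^t(|v_t|+|\nabla_\theta v|+\beta|v|)\). In \(L^2(dt\,d\theta)\) the operator \(S_+\) is symmetric and \(S_-\) is skew-symmetric. Put
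\[
I=\beta\int e^{t/2}\left(|v_t|^2+\beta^2|v|^2\right),\qquad I'=\beta\int e^{t/2}|\nabla_\theta v|^2.
\]
We have \(\rho'=-\frac14\beta e^{t/2}\) and
\[
[\partial_t^2+\rho^2+L_t,\,2\rho\,\partial_t+\rho']=4\partial_t\rho'\partial_t+\rho'''-4\rho^2\rho'-2\rho\,\partial_tL_t .
\]
The terms of \(\langle[S_+,S_-]v,v\rangle\) which contain \(z\) are bounded by \(C\beta^2\int e^{2t}(\beta|v|^2+|v||v_t|)\). For large \(\beta\) it follows that
\[
\|(S_++S_-)v\|^2\geq\|S_+v\|^2+\langle[S_+,S_-]v,v\rangle\geq\|S_+v\|^2+\tfrac15I-C\sqrt{r_0}\,(I+I').
\]
Pairing \(S_+v\) with \(\beta e^{t/2}v\) gives \(I'\leq C(I+\|S_+v\|^2)\). Also \(\|S_0v\|^2\leq C(I+I')/\beta\). Thus \(I\leq C\|(S_++S_-+S_0)v\|^2\) for small \(r_0\) and large \(\beta\), and so
\[
\beta^{3/2}\|u\|_{0,\nu+1/4}\leq C\|(\Delta+z)u\|_{0,\nu+2}.
\]

On a ball of radius \(r/\beta\) at distance \(r\) from \(x_0\), the weights vary by bounded factors and \((r/\beta)^2|z|\leq C_0\). Summing the rescaled interior elliptic estimates over such balls gives
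\[
\|u\|_{j+2,\nu+1/4}\leq C\beta^{-2}\|(\Delta+z)u\|_{j,\nu+2}+C\|u\|_{0,\nu+1/4},
\]
and the lemma follows.
\end{proof}

\begin{Prop}\label{prop-balls}
Let \(c_1,\dots,c_k\in\C\) be distinct and let \(K=kn\). For \(\mu\geq0\) put \(\Pi_\mu=\prod_i(\Delta-c_i\mu^2)\). Assume that on a fixed ball around \(x_0\)
\begin{equation}\label{inequality}
|\Pi_\mu^nu|\leq C_1\sum_{\ell=n}^K\ \sum_{a\leq3\ell/2}|\nabla^a\Delta^{K-\ell}u|.
\end{equation}
Then there are \(r_0,\beta_0,C\), independent of \(u\) and \(\mu\), such that for \(\beta\geq\beta_0+\mu\) and \(0<\delta<r_0/8\)
\begin{equation}\label{balls}
\|\omega u\|_{L^2(D_{r_0/2}\setminus D_{2\delta})}\leq C\beta^{2K}\left(\delta^{-2K}\omega(\delta)\|u\|_{C^{2K}(D_{2\delta})}+\omega(r_0/2)\|u\|_{C^{2K}(D_{r_0})}\right).
\end{equation}
\end{Prop}

\begin{proof}
Let \(v\) have compact support in \(D_{r_0}\setminus\{x_0\}\). If \(\Pi'\) arises from \(\Pi_\mu^n\) by deleting \(\ell\) of its \(K\) factors, then \(\ell\) applications of Lemma \ref{lem-carleman} give
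\begin{equation}\label{divisor}
\beta^{3\ell/2}\|\Pi'v\|_{2\ell,-7\ell/4}\leq C\|\Pi_\mu^nv\|_{0,0}.
\end{equation}
Let \(b\leq k-1\). By Lagrange interpolation at \(c_1,\dots,c_{b+1}\) and homogeneity, \(\Delta^b\) is a linear combination of products of \(b\) different factors of \(\Pi_\mu\), with coefficients independent of \(\mu\). For \(\ell\geq n\) the number \(K-\ell\) is a sum of \(n\) such exponents \(b\). Hence \eqref{divisor} also holds with \(\Delta^{K-\ell}\) in place of \(\Pi'\). For \(a\leq3\ell/2\) we get
\[
\|\nabla^a\Delta^{K-\ell}v\|_{0,0}\leq r_0^{\ell/4}\beta^{3\ell/2}\|\Delta^{K-\ell}v\|_{2\ell,-7\ell/4}\leq Cr_0^{1/4}\|\Pi_\mu^nv\|_{0,0},
\]
and \(C\) does not change when \(r_0\) is decreased.

Take \(v=\chi u\), where \(\chi\) is a standard cut-off function which equals one for \(2\delta\leq r\leq r_0/2\) and is supported in \(\delta<r<r_0\). Where \(\chi=1\) we use \eqref{inequality}, whose right-hand side is absorbed if \(r_0\) is small. The two remaining annuli contribute at most the right-hand side of \eqref{balls} to \(\|\Pi_\mu^nv\|_{0,0}\). Now apply \eqref{divisor} with \(\ell=K\).
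\end{proof}

\subsection{Proofs of Theorems \ref{thm-linear}, \ref{thm-nonlinear} and \ref{thm-geometric}}

\begin{proof}[Proof of Theorem \ref{thm-nonlinear}]
Let \(P\) be the linearization, and suppose that \(u=u_2-u_1\) vanishes to infinite order at \(x_0\). Near \(x_0\), Taylor's formula gives
\[
Pu=\sum_{i,j\leq d}b_{ij}(x)\left(\nabla^iu,\nabla^ju\right)
\]
with smooth bilinear maps \(b_{ij}\), which depend on \(u_1\) and \(u_2\). Choose \(n\) as in Lemma \ref{lem-normal} and put \(K=kn\geq d\). By Lemma \ref{lem-iterate},
\[
\Delta^Ku=B_nu+Q_nPu .
\]
The last term is a sum of bilinear expressions in \(\nabla^iu\) and \(\nabla^ju\) with \(i+j\leq2K+d\). In each of them one factor has order at most \(K+d/2\leq3K/2\), and the other is locally bounded. Therefore
\[
|Q_nPu|\leq C\sum_{a\leq3K/2}|\nabla^au|.
\]
Together with Lemma \ref{lem-normal} this proves \eqref{inequality} with \(\mu=0\).

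Let \(\delta\to0\) in \eqref{balls}. The first term on the right tends to zero, since \(u\) vanishes to infinite order. Letting \(\beta\to\infty\) next, we find \(u=0\) on \(D_{r_0/2}\). So the closed set of points at which \(u\) vanishes to infinite order is also open, and \(u=0\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-linear}]
The first statement is Theorem \ref{thm-nonlinear} for \(\cE=P\). In local coordinates, a zero of finite order lies on one of the countably many hypersurfaces \(\{\partial^\alpha u^i=0,\ d\partial^\alpha u^i\neq0\}\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-geometric}]
For maps it suffices to prove local coincidence, so we use a chart of \(N\). Then \eqref{eq-maps} is an equation for the functions \(\phi^\alpha\) with leading term \(\Delta^k\phi^\alpha\). Each remaining term is a smooth function of \(\phi\) times a contraction of tensors \(\nabla^iR^M\) and \(\nabla^j\phi^\gamma\) with \(j<2k\). If \(\nabla^j\phi^\gamma\) has weight \(j\), the total weight is at most \(2k\). In the linearization, the coefficient of the derivative of order \(2k-q\) is thus built from tensors of total weight at most \(q\). Each of them has at most twice as many indices in \(TM\) as its weight. By (S1) the linearization is admissible, and Theorem \ref{thm-nonlinear} applies.

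For submanifolds, write the second one near the point of contact as the graph \(\exp(u)\) of a normal field \(u\) over the first. Then \(u\) vanishes to infinite order at that point. Evaluate the left-hand side of \eqref{eq-sub} on the graph, transport it back along the geodesics and take the normal part. This defines an operator \(\cE\) of order \(2k\) with \(\cE(u)=\cE(0)=0\).

Write \(*\) for linear combinations of contractions. Under a normal variation \(v\), the metric and the second fundamental form vary by
\[
-2\langle A,v\rangle\qquad\text{and}\qquad\nabla^2v+A*A*v+R^N*v.
\]
The tangent and normal connections vary by \(\nabla A*v+A*\nabla v+R^N*v\). The components of \(\nabla^iR^N\) vary by \(\nabla^{i+1}R^N*v+\nabla^iR^N*(\nabla v+A*v)\). All these formulas preserve the weight if \(\nabla^jv\) has weight \(j-1\).

Hence, in the linearization of \(\cE\) at \(0\), the coefficient of \(\nabla^{2k-q}v\) is built from tensors \(\nabla^iA\) and \(\nabla^iR^N\) of total weight at most \(q\). These have at most \(i+2\leq2(i+1)\) and \(i+4\leq2(i+2)\) tangent indices, respectively. So the linearization is admissible. Its symbol is a non-zero multiple of \(|\xi|^{2k}\), and Theorem \ref{thm-nonlinear} gives \(u=0\).
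\end{proof}

\subsection{Proof of Theorem \ref{thm-eigen}}

The symbol \(\sigma\) of \(P\) is parallel and equivariant, and \(\sigma^*=(-1)^d\sigma\). Thus \((-1)^d\sigma(\xi)^2\) is symmetric and positive, and its distinct eigenvalues are \(\alpha_1|\xi|^{2d},\dots,\alpha_J|\xi|^{2d}\) with constants \(\alpha_j>0\). Put
\[
f(X,Y)=\prod_{j=1}^J(X-Y/\alpha_j)=\sum_{j=0}^Jf_jX^{J-j}Y^j,\qquad k=dJ,\qquad\mu=|\lambda|^{1/d}.
\]
Then \(f((-\Delta)^d,\lambda^2)=\pm\Pi_\mu\), where \(c_1,\dots,c_k\) are the solutions of \((-c)^d=1/\alpha_j\). These numbers are distinct. Define
\[
B_0=\operatorname{Id},\qquad B_{n+1}=\sum_{j=0}^Jf_j(-\Delta)^{d(J-j)}B_nP^{2j}.
\]
The operator \(B_n\) is independent of \(\lambda\) and admissible of weight \(2kn\). The leading symbols in the sum cancel, because \(f((-|\xi|^2)^d,\sigma(\xi)^2)=0\). So \(B_n\) has order at most \(2kn-n\). If \(Pu=\lambda u\), induction gives \(\Pi_\mu^nu=\pm B_nu\). For a fixed large \(n\), Lemma \ref{lem-normal} now yields \eqref{inequality} on \(M\), with \(C_1\) independent of \(\lambda\).

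Normalize \(\|u\|_{L^2(M)}=1\) and let \(\beta\geq\beta_0+\mu\). Elliptic estimates for \(Pu=\lambda u\) on balls of radius \(\delta/\beta\) give
\[
\|u\|_{C^{2K}(B_{2\delta}(x))}\leq C(\beta/\delta)^{2K+m}\|u\|_{L^2(B_{3\delta}(x))},\qquad\|u\|_{C^{2K}(M)}\leq C\beta^{2K+m}.
\]
Dividing \eqref{balls} by \(\omega(r_0/4)\), we obtain with some \(c>0\)
\[
\|u\|_{L^2(B_{r_0/4}(x))}\leq\delta^{-C\beta}\|u\|_{L^2(B_{3\delta}(x))}+Ce^{-c\beta}.
\]
Suppose that the left-hand side is at least \(e^{-C'(1+\mu)}\). Taking for \(\beta\) a large multiple of \(1+\mu\), we conclude that
\begin{equation}\label{small-ball}
\|u\|_{L^2(B_{3\delta}(x))}\geq\delta^{C''(1+\mu)},\qquad0<\delta<r_0/8,
\end{equation}
where \(C''\) depends on \(C'\). By a covering argument the supposition holds at some point \(x\). If it holds at \(x\), then \eqref{small-ball} with \(3\delta=r_0/8\) shows that it holds on \(B_{r_0/8}(x)\) with a larger \(C'\). After a number of steps independent of \(u\), it holds on all of \(M\). So \eqref{small-ball} holds everywhere with a uniform constant. \qed

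\subsection{The Skyrme energy}

We prove Theorem \ref{thm-skyrme} by gluing waves of increasing frequency, following the classical scheme of Pli\'s and Cohen \cite{Plis,Zuily}. The work lies in finding a branching complex characteristic of the Skyrme system, and in absorbing all errors into the two metrics.

The energy density is \(\mathcal L(\phi)=\sigma_1(g^{-1}\phi^*h)+\sigma_2(g^{-1}\phi^*h)\), where \(\sigma_1,\sigma_2\) are the elementary symmetric functions of the eigenvalues. Additional dimensions allow us to add a potential.

\begin{Lem}\label{lem-potential}
Let \(g_0,h_0\) be metrics near the origins of two Euclidean spaces. Let \(U(x,\psi)\) be a polynomial of degree at most two in \(\psi\), with coefficients smooth in \(x\). Then there are balls \(\Omega,\Omega'\) around the origins, a torus \(T\), and metrics on \(\Omega\times T\) and \(\Omega'\times T\) with the following property. If a map \(\psi\) from an open subset of \(\Omega\) to \(\Omega'\) is critical for \(\int(\mathcal L(\psi)+U(x,\psi))\,dV_{g_0}\), then \(\psi\times\operatorname{id}_T\) is critical for the Skyrme energy.
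\end{Lem}

\begin{proof}
Let \(f_1,\dots,f_J\) be the monomials of degrees one and two in \(\psi/\varepsilon\), each taken with both signs. On \(\Omega'=\{|\psi|<\varepsilon/2\}\) we have \(|f_\alpha|<1/2\). Put \(b=2J+4\) and fix a small ball \(\Omega\). For small \(\varepsilon\) we can write
\[
b^2U=U_0(x)-\sum_\alpha p_\alpha(x)^2f_\alpha(\psi)
\]
with smooth functions \(p_\alpha\) close to \(1\). There are smooth positive functions \(p',p''\) with \(p'+p''=b-1-2\sum p_\alpha\) and \(p'p''=\prod p_\alpha^{-2}\), since these two quantities are close to \(3\) and \(1\).

Let \(T\) have dimension \(2J+2\). Give \(\Omega\times T\) the metric \(g_0+\Gamma^{-1}\) and \(\Omega'\times T\) the metric \(bh_0+\Theta\), where
\begin{gather*}
\Gamma=\diag(p_1I_2,\dots,p_JI_2,p',p''),\qquad\Theta=\diag(\Theta_1,\dots,\Theta_J,1,1),\\
\Theta_\alpha=\begin{pmatrix}1&\sqrt{1/2+f_\alpha}\\ \sqrt{1/2+f_\alpha}&1\end{pmatrix}.
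\end{gather*}
Then \(\det\Gamma=1\) and \(\sigma_1(\Gamma\Theta)=b-1\), while \(\sigma_2(\Gamma\Theta)+\sum p_\alpha^2f_\alpha\) depends only on \(x\). So the density of \(\psi\times\operatorname{id}_T\) equals \(b^2(\mathcal L(\psi)+U)\) plus a function of \(x\).

The Euler--Lagrange expression of \(\psi\times\operatorname{id}_T\) is invariant under simultaneous translations of the two tori, and under the reflection \(y\mapsto-y\) of both. Hence its component along \(T\) vanishes. The other component is independent of \(y\), and therefore equals the Euler--Lagrange expression of the reduced density.
\end{proof}

Write \(\R^8=(\R^2)^4\), let \((a_1,a_2,a_3,a_4)=(1,2,4,5)\), and put \(Z=\diag(\sqrt{a_i}\,I_2)\). For \(\xi=(\xi^1,\dots,\xi^4)\in\C^8\) define, using the bilinear dot product,
\[
w_i=\xi^i\cdot\xi^i,\qquad X=\sum_iw_i,\qquad Y=\sum_i(25-a_i)w_i,\qquad Y_i=Y-a_iX.
\]
Let \(\xi,\epsilon_2,\dots,\epsilon_8\) be a real orthonormal basis. The coefficient of \(\theta^2\) in the density of the linear map \(Z+\theta\,v\otimes\xi\) is \(|v|^2+\sum_l|v\wedge Z\epsilon_l|^2\). Since \(\tr Z^2=24\), the linearized system at a map with differential \(Z\) has, up to a constant factor, the symbol
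\[
\cA(\xi)=\diag(Y_iI_2)+Z\xi\otimes Z\xi,
\]
which is positive definite for real \(\xi\neq0\). The formula for the determinant of a rank one perturbation gives
\[
\det\cA=Y\,Y_1Y_2Y_3Y_4\,\cP,\qquad\cP=X^{-1}\sum_iw_i\prod_{l\neq i}Y_l ,
\]
and \(\cP\) is a polynomial of degree six. Where \(\cP=0\) and all \(Y_i\neq0\), the vector \(e(\xi)=\diag(Y_i^{-1}I_2)Z\xi\) lies in the kernel of \(\cA(\xi)\).

\begin{Lem}\label{lem-branch}
There are linearly independent \(\eta,\eta',\nu\in\R^8\) such that for small \(s>0\) the equation \(\det\cA(\eta+s\eta'-i\gamma\nu)=0\) has sixteen distinct roots \(\gamma\). One of them is a convergent power series in \(s^{1/p}\),
\[
\gamma(s)=1+c\,s^{1/p}+\dots,\qquad p\geq2,\quad\Re c<0,
\]
along which \(\cP=0\) and all \(Y_i\neq0\), also at \(s=0\). The real and imaginary parts of \(e_*=e(\eta-i\nu)\) are linearly independent.
\end{Lem}

\begin{proof}
Put \((d_1,\dots,d_4)=(2,1,-1,-2)\), so that \(d_i=3-a_i\). Choose a real solution \(w\neq0\), with all \(|w_i|<1\), of
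\[
\sum w_i/d_i=0,\qquad\sum w_i/d_i^2=0,\qquad\sum(19+d_i)w_i=0.
\]
Then \(X=\sum w_i\neq0\). Otherwise \(\sum w_id_i^l\) would vanish for \(l=-2,-1,0,1\), which forces \(w=0\). The third equation says that \(Y=3X\), so \(Y_i=d_iX\neq0\). Define \(\xi_*=\eta-i\nu\) by
\[
\xi_*^l=\left(\sqrt{(1+w_l)/2},\,-i\sqrt{(1-w_l)/2}\right),\qquad l=1,\dots,4.
\]
The vectors \(\eta,\nu\) are independent. Since \(e_*\) is the image of \(\xi_*\) under an invertible real matrix, so are \(\Re e_*\) and \(\Im e_*\).

Near \(\xi_*\), both \(\cP\) and \(\det\cA\) are non-vanishing multiples of \(F=\sum w_i/(Y/X-a_i)\). The first two equations give
\[
F(\xi_*)=0,\qquad dF_{\xi_*}(\zeta)=2\sum_ld_l^{-1}\,\xi_*^l\cdot\zeta^l.
\]
Thus \(dF_{\xi_*}\neq0\). It vanishes on \(\xi_*\), and also on \(\bar\xi_*\) because \(\sum1/d_l=0\). Hence it vanishes on \(\eta\) and \(\nu\), and \(\gamma=1\) is a zero of \(F(\eta-i\gamma\nu)\) of some order \(p\geq2\). This order is finite since \(\det\cA(\nu)\neq0\).

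We claim that \(\det\cA\) has no repeated factor. By ellipticity its real factors are definite, so they have even degree. The real irreducible factor of \(\cP\) which vanishes at \(\xi_*\) is simple, because \(dF_{\xi_*}\neq0\). It is not quadratic, because a definite quadratic form has simple roots on the plane spanned by \(\eta\) and \(\nu\). So its degree is at least four, and \(\cP\) has no repeated factor. The quadratic forms \(Y,Y_1,\dots,Y_4\) are irreducible and pairwise non-proportional. Modulo \(Y_i\) the polynomial \(X\cP\) is a non-zero constant times \(X^3w_i\), and modulo \(Y\) it is a non-zero constant times \(X^3\sum w_l/a_l\). So none of these forms divides \(\cP\), which proves the claim.

Consequently the discriminant of \(\gamma\mapsto\det\cA(\zeta-i\gamma\nu)\) is a non-zero polynomial in \(\zeta\). Choose a real \(\eta'\) such that \(dF_{\xi_*}(\eta')\neq0\) and the discriminant does not vanish identically on \(\eta+\R\eta'\). Solving \(F(\eta+s\eta'-i\gamma\nu)=0\) for \(s\) gives \(s=c'(\gamma-1)^p+\dots\) with \(c'\neq0\). Inverting this series yields \(\gamma(s)\), where \(c\) is any \(p\)-th root of \(1/c'\). After replacing \(\eta'\) by \(-\eta'\) if necessary, one of these roots has negative real part.
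\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-skyrme}]
\emph{Step 1: the background.} On \(\R^8\) put \(t=\nu\cdot x\). Choose \(\varpi\in\R^8\) with \(\varpi\cdot\eta=1\) and \(\varpi\cdot\nu=\varpi\cdot\eta'=0\), and let \(W(t)\xi=\xi+t(\varpi\cdot\xi)\eta'\). Then
\[
\det W=1,\qquad W(t)\nu=\nu,\qquad W(t)(\eta+s\eta')=\eta+(s+t)\eta'.
\]
Define metrics on \(\R^8\) and on \(\R^8\times\R\) by
\[
g_0=|W(t)^{-\top}dx|^2,\qquad h_0=|ZW(t)^{-\top}dx|^2+dz^2.
\]
Let \(\cE\) be the Euler--Lagrange expression of \(\int\mathcal L\,dx\) in these coordinates, and let \(P\) be its linearization at \(\psi_1(x)=(x,0)\). The coefficients of \(P\) depend only on \(t\). By the symmetries of the variable \(z\), the operator \(P\) splits into a part acting on \(\R^8\)-valued functions and a scalar part which annihilates constants. The first part has the symbol \(W^{-1}\cA(W\xi)W^{-\top}\), up to a constant factor.

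\emph{Step 2: exact waves.} Fix a large number \(L\). For large \(j\) put
\[
t_j=j^{-1/L},\qquad\delta_j=t_j-t_{j+1}\sim t_j^{L+1}/L,\qquad s_j=t_j^6,\qquad I_j=[t_{j+1},t_{j-1}].
\]
Let \(\Phi(t)=e^{1/t}\) and \(\Phi_j=\Phi(t_j)\). Define \(\lambda_j\) by \(\lambda_j\Re\gamma(s_j)=-\Phi'(t_j)\), so that \(\lambda_j\sim t_j^{-2}\Phi_j\). We look for a solution of \(P(v_j,0)=0\) on \(\{t\in I_j\}\) of the form
\[
v_j=\Re\left(e^{i\lambda_j(\eta+(s_j-t_j)\eta')\cdot x}\,W(t)^\top V_j(t)\right).
\]
Put \(s=s_j+t-t_j\), which is \((1+o(1))s_j\) on \(I_j\). The equation for \(y=(V_j,V_j'/\lambda_j)\) reads \(y'=(\lambda_j\mathcal M(s)+O(1))y\). The matrix \(\mathcal M(s)\) is polynomial in \(s\), and its eigenvalues are the roots \(\gamma=\gamma_1,\dots,\gamma_{16}\) of Lemma \ref{lem-branch}.

These roots and their eigenvectors have Puiseux expansions. So for small \(s>0\) each \(\Re(\gamma_l-\gamma)\) has a fixed sign or vanishes identically. Moreover \(\mathcal M\) is diagonalized by a matrix \(\Sigma(s)\) with \(\Sigma,\Sigma^{-1},\Sigma'=O(s^{-C})\), whose first column tends to \((e_*,e_*)\). The substitution \(y=\exp(\lambda_j\int_{t_j}^t\gamma)\,\Sigma\zeta\) gives
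\[
\zeta_l'=\lambda_j(\gamma_l-\gamma)\zeta_l+(\Xi\zeta)_l,\qquad\Xi=O(s^{-C}).
\]
As in Levinson's theorem \cite{Levinson}, we integrate the \(l\)-th equation from the left endpoint of \(I_j\) if \(\Re(\gamma_l-\gamma)\leq0\), and from the right endpoint otherwise. The exponential kernels then have modulus at most one. A Neumann series gives a solution \(\zeta=(1,0,\dots,0)+O(s_j^{-C}\delta_j)\). The exponents \(C\) do not depend on \(L\). For large \(L\) we thus obtain, after a normalization,
\[
\left(V_j,V_j'/\lambda_j\right)=\exp\left(-\Phi_j+\lambda_j\int_{t_j}^t\gamma\right)\big((e_*,e_*)+o(1)\big)\qquad\text{on }I_j.
\]
Since \(\Re e_*\) and \(\Im e_*\) are independent, \(|v_j|\geq|V_j|/C\). By the differential equation, the derivatives of \(v_j\) of order \(l\) are \(O(\lambda_j^l|V_j|)\).

On \(I_j\) we have \(\Phi''=O(\lambda_jt_j^{-2})\). This is negligible compared with
\[
2\kappa_j:=-\lambda_j\Re\gamma'(s_j)\sim p^{-1}|\Re c|\,\lambda_js_j^{1/p-1}\geq\lambda_jt_j^{-3}/C.
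\]
By Taylor's formula and the choice of \(\lambda_j\),
\begin{equation}\label{gauss}
\log|V_j(t)|=-\Phi(t)-(1+o(1))\kappa_j(t-t_j)^2+O(1),\qquad t\in I_j.
\end{equation}
For large \(L\) we have \(\kappa_{j+1}/\kappa_j\to1\) and, for large \(j\), \(\kappa_j\delta_j^2\geq\sqrt{\lambda_j}\). Both \(\kappa_j\delta_j^2\) and the oscillation of \(\Phi\) on \(I_j\) are \(o(t_j\Phi_j)\). In particular,
\begin{equation}\label{size}
\log|V_j|=-\Phi_j+o(t_j\Phi_j)\qquad\text{on }I_j.
\end{equation}

\emph{Step 3: gluing.} Call \(\{|t-t_j|\leq\delta_j/3\}\) the \(j\)-th core, and call the region between the cores \(j+1\) and \(j\) the \(j\)-th gap. Let \(\chi_j(t)\) be a standard cut-off function supported in the interior of \(I_j\), equal to one on the \(j\)-th core and on the two adjacent gaps. Let \(z(t)\) be the constant \(\exp(-(1+t_j)\Phi_j)\) on the \(j\)-th gap. On the cores, interpolate between these constants by a standard cut-off function. Put
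\[
u=\Big(\sum_j\chi_jv_j,\ z\Big)\quad\text{for small }t>0,\qquad u=0\quad\text{for }t\leq0.
\]
By \eqref{size} the map \(u\) is smooth, and \(u\neq0\) for \(t>0\). Let \(\psi_2=\psi_1+u\) and \(\varrho=\cE(\psi_2)-\cE(\psi_1)\). Then \(\varrho-Pu\) is at least quadratic in \(u\) and its derivatives. For \(t>0\) define the symmetric matrix
\[
S=\frac{\varrho\otimes u+u\otimes\varrho}{|u|^2}-\frac{(\varrho\cdot u)\,u\otimes u}{|u|^4},\qquad\text{so that}\qquad Su=\varrho.
\]
We claim that \(S\) and all its derivatives tend to zero as \(t\to0\).

On the \(j\)-th core, \eqref{gauss} gives \(|\chi_{j\pm1}V_{j\pm1}|\leq e^{-\sqrt{\lambda_j}/4}|V_j|\), and \eqref{size} gives the same bound for \(z\). Their derivatives obey this bound up to powers of \(\lambda_j\). Hence \(|u|\geq|V_j|/C\). Since \(P(v_j,0)=0\), every derivative of \(\varrho\) is \(O(\lambda_j^Ce^{-\sqrt{\lambda_j}/4}|V_j|)\). So every derivative of \(S\) is \(O(\lambda_j^Ce^{-\sqrt{\lambda_j}/4})\), with \(C\) depending on its order.

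On the \(j\)-th gap, the cut-off functions and \(z\) are constant, so \(Pu=0\). Every derivative of \(u\) is at most \(e^{-(1+o(1))\Phi_j}\), and hence every derivative of \(\varrho\) is at most \(e^{-(2+o(1))\Phi_j}\). On the other hand \(|u|\geq z=e^{-(1+o(1))\Phi_j}\). Thus every derivative of \(S\) is at most \(e^{-(1+o(1))\Phi_j}\). This proves the claim, and \(S\) extends smoothly by zero to \(t\leq0\).

Finally, define
\[
U(x,\psi)=-\cE(\psi_1)(x)\cdot\psi-\tfrac12\,(\psi-\psi_1(x))\cdot S(x)(\psi-\psi_1(x)).
\]
Both \(\psi_1\) and \(\psi_2\) solve \(\cE(\psi)+\partial_\psi U=0\), and \(dV_{g_0}=dx\). Apply Lemma \ref{lem-potential}, and shrink the ball \(\Omega\) so that both maps take values in \(\Omega'\). Then \(\psi_1\times\operatorname{id}_T\) and \(\psi_2\times\operatorname{id}_T\) are critical points of the Skyrme energy on the connected manifold \(\Omega\times T\). They agree where \(t\leq0\) and differ at every point with \(t>0\).
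\end{proof}

\end{document}
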